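\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\begin{document}

\title{Effective algebraic degeneracy by reduction modulo two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that a generic complex hypersurface
$X\subset\PP^{n+1}$ of dimension $n\geqslant 2$ and degree
$d\geqslant 3(n+1)^{2n+6}$ contains no nonconstant entire curve. In
particular, we recover the algebraic degeneracy theorem of Diverio, Merker
and Rousseau for all $d\geqslant 2^{n^5}$. The proof specializes $X$ to
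characteristic two, where the required positivity follows from one
dimension count and one Chern class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conjecture going back to Green and Griffiths~\cite{GG} predicts that the
nonconstant entire curves in a projective variety of general type, taken
all together, are not Zariski dense. For generic hypersurfaces of large
degree, Siu~\cite{Siu04,Siu15} proposed to construct jet differentials and
then to differentiate them along slanted vector fields. Following this
plan, Diverio, Merker and Rousseau obtained the first effective statement
valid in every dimension.

\begin{theorem}[\cite{DMR}]\label{main}
Let $n\geqslant 2$ and $d\geqslant 2^{n^5}$. A generic smooth hypersurface
$X\subset\PP^{n+1}_\CC$ of degree $d$ has a proper algebraic subset $Y$
containing the images of all nonconstant holomorphic maps $\CC\to X$.
\end{theorem}

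Here and below, \emph{generic} means that the equation of $X$ lies in a
nonempty Zariski open set. The aim of this paper is a simple proof of
Theorem~\ref{main}. It gives $Y=\emptyset$, in a larger range of degrees.

\begin{theorem}\label{hyp}
Let $n\geqslant 2$ and
\[
d\geqslant 3\,(n+1)^{2n+6}.
\]
If $X\subset\PP^{n+1}_\CC$ is a generic hypersurface of degree $d$, then
every holomorphic map $\CC\to X$ is constant.
\end{theorem}

Statements of this kind are known, and their proofs follow two routes. The
first is that of~\cite{DMR}, which combines Morse inequalities on a jet
space, estimates for a large intersection product, and slanted vector
fields. B\'erczi and Kirwan~\cite{BK} reached a polynomial bound in this
way, and Cadorel~\cite{Cad} obtained one more simply with Green--Griffiths
jets. A technique of Riedl and Yang~\cite{RY} then leads from degeneracy to
hyperbolicity.

The second route is due to Brotbek~\cite{Bro}. He showed that a certain
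line bundle on a blow-up of the Demailly--Semple tower is ample for special
hypersurfaces, hence for generic ones. Deng~\cite{Deng} made this effective,
with a bound comparable to that of Theorem~\ref{hyp}. Demailly~\cite{Dem}
gave a shorter version, the simplest earlier proof known to us, which still
works with Wronskians on the tower. Both routes end with the fundamental
vanishing theorem for jet differentials. Recently, by a different and much
longer argument, Guo, Hou and Xie~\cite{GHX} obtained hyperbolicity for
$d\geqslant 2n$ and $n$ large, on a set of equations which has full measure
but is not known to contain a Zariski open set.

Our proof is closest to those of Brotbek and Deng. It has two ingredients.

The first is a criterion (Section~\ref{sec-curves}). We view an $n$-jet of
a curve as a subscheme of length $n+1$ of projective space. If a suitable
line bundle is ample on the space of those subschemes which lie in $X$, then
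Liouville's theorem excludes entire curves from $X$. Ampleness is an open
condition over $\ZZ$, so it is enough to check it for a single equation,
which may be singular and may have any characteristic.

The second is such an equation (Section~\ref{sec-two}). We take
\[
F(z)=G(z,z^r),\qquad z^r:=(z_0^r,\dots,z_{n+1}^r),
\]
where $G$ is a generic bihomogeneous form. These are Brotbek's equations,
which descend from~\cite{MN,BD}. The new step is to read them in
characteristic two, with $r$ divisible by a large enough power of two. Then
\emph{the map $z\mapsto z^r$ is constant on every $n$-jet}, so that on jets
based at $x$ the equation $F(z)=0$ is just $G(z,x^r)=0$. In characteristic
zero the monomials in $z^r$ have to be differentiated, and the resulting
expressions degenerate along the coordinate hyperplanes; this is why
\cite{Bro,Deng} must resolve a rational map to a Grassmannian and argue
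stratum by stratum. None of this is needed here. Nor do we use the jet tower,
Morse inequalities, slanted vector fields or the fundamental vanishing theorem.

Several other ideas are borrowed. The use of openness of ampleness, and of
Wronskians as Pl\"ucker coordinates, is Brotbek's. The constant
$\delta^{N-1}$ in Section~\ref{sec-two} was found by Deng, through a
computation on a Grassmannian. Lemma~\ref{codim} is an estimate in the
manner of Benoist~\cite{Ben}, used for the same purpose in~\cite{BD,Bro}.
Jets are compactified inside Grassmannians and Hilbert schemes
in~\cite{BS,Ber}. That Liouville's theorem can replace the vanishing theorem
for Brody curves is well known, \emph{cf.}~\cite{Dem}. Finally, reducing
modulo $p$ in order to use Frobenius is a classical device~\cite{Mori},
although we know of no earlier application of it to the present problem.

We do not recover the polynomial bounds of~\cite{BK,Cad}, nor the separate
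numerical bounds given in~\cite{DMR} for $n\leqslant 6$.

\section{Preliminaries}

Throughout, $N:=n+1$. The letter $K$ denotes an algebraically closed field,
and $S_e(K)$ is the space of forms of degree $e$ in $N+1$ variables over $K$.

\subsection{Jets as finite subschemes}
Let $\Hilb$ be the Hilbert scheme of subschemes of length $N$ of
$\PP^N_\ZZ$. It is projective over $\ZZ$ (\cite{FGA}). Let $J$ be the
$\QQ$-variety of jets
\[
\gamma\colon\Spec\QQ[\varepsilon]/(\varepsilon^N)\longrightarrow\PP^N
\qquad\text{with }\gamma'(0)\neq 0 .
\]
In an affine chart a jet consists of $N$ polynomials of degree $<N$, so $J$
is integral of dimension $N^2$. Since $\gamma'(0)\neq0$, every $\gamma$ is a
closed immersion, and we get a morphism
\[
J\longrightarrow\PP^N_\ZZ\times\Hilb,\qquad
\gamma\longmapsto\big(\gamma(0),\,\text{image of }\gamma\big).
\]
We denote by $T$ the closure of its image, with the reduced structure.

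\begin{lemma}\label{T}
For every $K$ one has $\dim T_K\leqslant N^2$, and for every
$(x,\xi)\in T(K)$ the scheme $\xi$ is supported at $x$.
\end{lemma}

\begin{proof}
The scheme $T$ is integral and dominates $\Spec\ZZ$, so it is flat over
$\ZZ$. As it is projective, all its fibers have the same dimension
(\cite[III.9.10]{Har}), and $J$ dominates the generic fiber.

The triples $(x,\xi,x')$ with $x'\in\xi$ form the universal subscheme over
$\PP^N_\ZZ\times\Hilb$. Its projection is finite and flat, hence open. So
the image of $\{x'\neq x\}$ is an open set. This set misses the image of
$J$, and therefore misses $T$.
\end{proof}

\subsection{Two line bundles}\label{bundles}
Pushing $\OO(e)$ forward from the universal subscheme gives a vector bundle
$E_e$ of rank $N$ on $T$, with fiber $H^0(\xi,\OO_\xi(e))$ at $(x,\xi)$.
Fix $e\geqslant N$. The ideal sheaf of a subscheme of length $N$ is
$N$-regular (\cite{Got}). Consequently the restriction map
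\begin{equation}\label{restr}
S_e(K)\longrightarrow H^0(\xi,\OO_\xi(e))
\end{equation}
is surjective, and its kernel defines $\xi$. These quotients give a morphism
from $T$ to a Grassmannian which is injective on geometric points, hence
finite. We put
\[
L:=\det E_e,\qquad
H:=\text{the pull-back of $\OO(1)$ by }(x,\xi)\mapsto x .
\]
Being the pull-back of the Pl\"ucker bundle, $L$ is ample.

At a point $(x,\xi)$, the fiber of $H^{-1}$ is the line $x\subset K^{N+1}$.
The fiber of $L^{-1}$ is the line in $\bigwedge^N S_e(K)^*$ spanned by
$\lambda_0\wedge\dots\wedge\lambda_{N-1}$, where the $\lambda_j$ are any $N$
linear functionals whose common kernel is the kernel of~\eqref{restr}.

A form $F\in S_d(K)$ defines a section of $E_d$ on $T_K$. Its zero scheme is
\[
T_F=\{(x,\xi)\in T_K : F|_\xi=0\}.
\]

\subsection{Three classical theorems}
The following results will be used once each.

\begin{theorem}[Brody \cite{Brody}]\label{brody}
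A compact Hermitian manifold which admits a nonconstant entire curve also
admits a nonconstant entire curve with bounded derivative.
\end{theorem}

\begin{theorem}[Grothendieck {\cite[4.7.1]{EGA}}]\label{open}
Let $Z\to B$ be a proper morphism of noetherian schemes and let $A$ be a
line bundle on $Z$. The points $b\in B$ such that $A$ is ample on the fiber
$Z_b$ form an open set.
\end{theorem}

\begin{theorem}[Kleiman \cite{Kle}]\label{kleiman}
On a projective scheme over $K$, the tensor product of an ample line bundle
with a nef line bundle (one of degree $\geqslant 0$ on every curve) is ample.
\end{theorem}

Note that Theorem~\ref{open} requires no flatness.

\section{Exclusion of entire curves}\label{sec-curves}

We first reduce the problem to finding one equation over one field.

\begin{theorem}\label{criterion}
Let $d,e,m,r$ be positive integers with $e\geqslant N$ and
\begin{equation}\label{ineq}
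r>mNe .
\end{equation}
Suppose that, for some $K$ of any characteristic and some $F_0\in S_d(K)$,
the line bundle $A:=L^m\otimes H^{-r}$ is ample on $T_{F_0}$. Then a generic
hypersurface of degree $d$ in $\PP^N_\CC$ contains no nonconstant entire curve.
\end{theorem}

\begin{proof}
\emph{Passage to $\CC$.} Let $B$ be the affine space over $\ZZ$ whose
coordinates are the coefficients of a form of degree $d$. The universal form
defines a section of $E_d$ on $B\times T$. Its zero scheme is proper over
$B$, and its geometric fibers are the $T_F$. Ampleness is unaffected by
extension of the ground field, so the open subset of $B$ given by
Theorem~\ref{open} is nonempty. It therefore contains $\{\Delta\neq0\}$ for
some nonzero polynomial $\Delta$ with integer coefficients. Thus $A$ is
ample on $T_F$ for every $F\in S_d(\CC)$ with $\Delta(F)\neq 0$.

Take such an $F$ with $X=\{F=0\}$ smooth, and suppose that $X$ contains a
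nonconstant entire curve $f$. By Theorem~\ref{brody}, we may assume that $f$
is Lipschitz for the Fubini--Study metric. Choose a holomorphic lift
$\ff=(f_0,\dots,f_N)\colon\CC\to\CC^{N+1}\setminus\{0\}$. We give
$\CC^{N+1}$ the maximum norm and $\bigwedge^NS_e(\CC)^*$ any norm.

\smallskip
\emph{The Wronskian.} For $t\in\CC$, define linear functionals on
$S_e(\CC)$ and their exterior product by
\[
\lambda_j(t)\colon P\longmapsto (P\circ\ff)^{(j)}(t),\qquad
w(t):=\lambda_0(t)\wedge\dots\wedge\lambda_{N-1}(t).
\]
We claim that, for some constant $C_1$,
\begin{equation}\label{wronskian}
\|w(t)\|\leqslant C_1\,\|\ff(t)\|^{Ne}\qquad(t\in\CC).
\end{equation}
Given $t$, choose $i$ with $|f_i(t)|=\|\ff(t)\|$. Since $f$ is Lipschitz,
$\|\ff/f_i\|\leqslant 2$ on a disc centered at $t$ whose radius does not
depend on $t$. By Cauchy's inequalities, the vector $w$ formed with the lift
$\ff/f_i$ is bounded at $t$ by a constant independent of $t$. On the other
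hand, by the Leibniz rule, multiplying the lift by a function $u$ transforms
the $\lambda_j$ by a triangular matrix with diagonal entries $u^e$, and so
multiplies $w$ by $u^{Ne}$. This proves~\eqref{wronskian}.

\smallskip
\emph{Liouville's theorem.} The set $\Omega=\{f'\neq0\}$ has discrete
complement in $\CC$. For $t\in\Omega$, the jet
$\varepsilon\mapsto f(t+\varepsilon)$ is a point of $J(\CC)$, and we obtain
a holomorphic map
\[
\widetilde f\colon\Omega\longrightarrow T_F,\qquad t\longmapsto(f(t),\xi_t).
\]
A form of degree $e$ vanishes on $\xi_t$ exactly when it is killed by
$\lambda_0(t),\dots,\lambda_{N-1}(t)$. By Subsection~\ref{bundles}, $w$ and
$\ff$ are therefore nowhere vanishing holomorphic sections of
$\widetilde f^*L^{-1}$ and $\widetilde f^*H^{-1}$.

Fix $t_0\in\Omega$. As $A$ is ample on $T_F$, some power $A^s$ with
$s\geqslant1$ has a section $\sigma$ which is nonzero at $\widetilde f(t_0)$.
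In the trivialization given by $w$ and $\ff$, the section
$\widetilde f^*\sigma$ is a holomorphic function $g$ on $\Omega$ with
$g(t_0)\neq0$. Our norms induce continuous metrics on $L$ and $H$, for which
$\sigma$ is bounded because $T_F$ is compact. With~\eqref{wronskian}, this gives
\[
|g|\leqslant C_2\,\|w\|^{sm}\,\|\ff\|^{-sr}\leqslant C_3\,\|\ff\|^{-b},
\qquad b:=s(r-mNe)\geqslant1 .
\]
The functions $gf_0^b,\dots,gf_N^b$ are thus bounded on $\Omega$. They extend
holomorphically to $\CC$ and are constant by Liouville's theorem. Since
$g(t_0)\neq0$, the point $[f_0^b:\dots:f_N^b]$ is constant near $t_0$. So
$f$ takes only finitely many values there, which contradicts $f'(t_0)\neq0$.
\end{proof}

\section{Construction of an equation in characteristic two}\label{sec-two}

In this section $K=\overline{\mathbb F}_2$, $e\geqslant N$ and $\delta:=N^2$.

\begin{theorem}\label{example}
Let $q\geqslant N$ be a power of $2$ and let $r$ be a positive multiple of
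$q$. There is a form $F$ of degree $e+r\delta$ over $K$ such that
$L^m\otimes H^{-r}$ is ample on $T_F$ for $m=\delta^{N-1}+1$.
\end{theorem}

\subsection{A dimension count}
Let $V$ be the space of forms of degree $\delta$ over $K$ in new variables
$y_0,\dots,y_N$.

\begin{lemma}\label{codim}
The tuples $(g_1,\dots,g_N)\in V^N$ with infinitely many common zeros in
$\PP^N$ form a closed subset of codimension $\geqslant\delta+1$.
\end{lemma}

\begin{proof}
For $0\leqslant j\leqslant N$, let $\Sigma_j\subset V^j$ be the set of tuples
whose common zero set has dimension $>N-j$. It is closed by semicontinuity
of fiber dimension. We show by induction that it has codimension
$\geqslant\delta+1$, starting from $\Sigma_0=\emptyset$.

The part of $\Sigma_j$ lying over $\Sigma_{j-1}$ has codimension
$\geqslant\delta+1$ by the induction hypothesis. If
$(g_1,\dots,g_{j-1})\notin\Sigma_{j-1}$, the common zero set of these forms
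has pure dimension $N-j+1\geqslant1$, and $(g_1,\dots,g_j)\in\Sigma_j$ only if
$g_j$ vanishes on one of its finitely many components. Each component
contains $\delta+1$ distinct points. These impose independent conditions on
$V$, because a product of $\delta$ linear forms can vanish at any $\delta$ of
them and not at the remaining one. So the fiber of $\Sigma_j$ over
$(g_1,\dots,g_{j-1})$ has codimension $\geqslant\delta+1$ in $V$.
\end{proof}

\begin{lemma}\label{G}
There is a form $G(z,y)$ of bidegree $(e,\delta)$ over $K$ such that, for
every $(x,\xi)\in T(K)$, only finitely many $y\in\PP^N(K)$ satisfy
$G(\,\cdot\,,y)|_\xi=0$.
\end{lemma}

\begin{proof}
Put $W=S_e(K)\otimes V$. The pairs $((x,\xi),G)$ for which finiteness fails
form a closed subset $\Sigma$ of $T_K\times W$, again by semicontinuity.
For fixed $(x,\xi)$, the surjection~\eqref{restr} induces a linear surjection
\[
W\longrightarrow H^0(\xi,\OO_\xi(e))\otimes V\simeq V^N ,
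\]
and the fiber of $\Sigma$ over $(x,\xi)$ is the preimage of the set in
Lemma~\ref{codim}. By Lemma~\ref{T},
\[
\dim\Sigma\leqslant N^2+\dim W-(\delta+1)<\dim W .
\]
Hence $\Sigma$ does not project onto $W$.
\end{proof}

\subsection{The Frobenius identity}
With $G$ as in Lemma~\ref{G}, we set
\[
F(z):=G(z,z^r),\qquad z^r=(z_0^r,\dots,z_N^r).
\]
This form has degree $e+r\delta$. The next lemma is the only place where the
characteristic matters.

\begin{lemma}\label{frobenius}
If $(x,\xi)\in T_F(K)$, then $G(\,\cdot\,,x^r)|_\xi=0$.
\end{lemma}

\begin{proof}
Say $x_0\neq0$, and work in the affine chart $z_0=x_0=1$. By Lemma~\ref{T},
$\OO_\xi$ is a local ring of length $N$ whose maximal ideal $\mathfrak m$
contains the $z_i-x_i$. Since $\mathfrak m^N=0$ and $q\geqslant N$,
\[
z_i^q-x_i^q=(z_i-x_i)^q=0\quad\text{in }\OO_\xi .
\]
As $q$ divides $r$, it follows that $z_i^r=x_i^r$ in $\OO_\xi$. Therefore
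$G(z,x^r)=F(z)=0$ in $\OO_\xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{example}}
Let $C$ be a smooth connected projective curve with a morphism
$C\to T_F$, $c\mapsto(x_c,\xi_c)$. We claim that
\begin{equation}\label{nef}
r\,\deg_C H\leqslant\delta^{N-1}\deg_C L .
\end{equation}

The form $G$ defines a section of the rank $N$ bundle
$E_e\boxtimes\OO(\delta)$ on the smooth $(N+1)$-fold $C\times\PP^N$. Its
zero scheme
\[
\Gamma=\{(c,y): G(\,\cdot\,,y)|_{\xi_c}=0\}
\]
has finite fibers over $C$ by Lemma~\ref{G}. So $\Gamma$ has the expected
dimension one, and its fundamental cycle represents the top Chern class of
the bundle (\cite[Proposition~14.1]{Ful}). Let $h$ be the hyperplane class
of $\PP^N$. Since the higher Chern classes of $E_e$ vanish on a curve,
\[
[\Gamma]=(\delta h)^N+c_1(L)\,(\delta h)^{N-1},
\qquad\text{whence}\qquad
h\cdot[\Gamma]=\delta^{N-1}\deg_CL .
\]
By Lemma~\ref{frobenius}, one component of $\Gamma$ is the graph of
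$c\mapsto x_c^r$, and $h$ has degree $r\deg_CH$ on this graph. On the other
components $h$ has nonnegative degree. This proves~\eqref{nef}.

Applied to the normalizations of the curves in $T_F$,
inequality~\eqref{nef} says that $L^{m-1}\otimes H^{-r}$ is nef on $T_F$.
As $L$ is ample, so is $L^m\otimes H^{-r}$, by Theorem~\ref{kleiman}.
\qed

\section{The effective bound on the degree}

It remains to choose $e$ and $r$ for a given degree $d$.

\begin{proof}[Proof of Theorem~\ref{hyp}]
The hypothesis reads $d\geqslant3N^{2N+4}$. Keep $\delta=N^2$ and
$m=\delta^{N-1}+1$, and let $q$ be the power of $2$ with
$N\leqslant q\leqslant 2N-1$. Dividing $d-N$ by $q\delta$, we can write
\[
d=e+r\delta,\qquad q\mid r,\qquad N\leqslant e<N+q\delta\leqslant2N^3 .
\]
Since $1+N^3\leqslant\frac12N^{2N+1}$, we have
\[
e+mNe\,\delta=e\,\big(1+N^3+N^{2N+1}\big)
<2N^3\cdot\tfrac32N^{2N+1}\leqslant d=e+r\delta .
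\]
Thus $r>mNe$, which is~\eqref{ineq}. Theorem~\ref{example} now provides the
form $F_0$ of degree $d$ required by Theorem~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $n\geqslant2$ we have $3\leqslant n+1\leqslant2^n$ and
$2n+7\leqslant n^4$, so that
\[
3\,(n+1)^{2n+6}\leqslant(n+1)^{2n+7}\leqslant2^{n(2n+7)}\leqslant2^{n^5}.
\]
Theorem~\ref{hyp} therefore applies to every $d\geqslant2^{n^5}$, and we may
take $Y=\emptyset$.
\end{proof}

\end{document}
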